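\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\def\T{{\mathbb T}}\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}
\def\d{\,{\rm d}}
\def\L{{\mathcal L}}\def\P{{\mathcal P}}\def\Q{{\mathcal Q}}
\def\I{{\mathcal I}}\def\N{{\mathcal N}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title[Unique continuation for KdV from measurable sets]{The periodic KdV is determined by its values on any set of positive measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two solutions of the KdV equation on the torus, one in $L^2$ and the other in $H^2$, are identical as soon as they agree on a space-time set of positive measure. No smallness or analyticity is assumed. We deduce a nonlinear observability inequality, exact controllability near every $H^2$ trajectory from any such set, and global exponential stabilization in $L^2$ by damping on measurable sets. The proof rests on an alternative: either the solutions are analytic, or their own high frequencies force the Lenard recursion to preserve the space of invisible solutions.
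\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper concerns the Korteweg--de Vries (KdV) equation on $\T=\R/2\pi\Z$,
\begin{equation}\label{kdv}
\partial_tu+\partial_x^3u+u\partial_xu=0,
\end{equation}
observed or controlled on a set $G\subset[0,T]\times\T$ about which we only know that it has positive Lebesgue measure. Solutions are real-valued, and are those given by Bourgain's global $L^2$ theory \cite{Bou93}.

For open control regions the theory is well developed. Russell and Zhang \cite{RZ96} proved controllability and stabilization near constant states, and Laurent, Rosier and Zhang \cite{LRZ10} removed the smallness assumption. Large data are accessible there because of unique continuation from open sets, which goes back to Saut and Scheurer \cite{SS87}. See \cite{Zha92,Bou97,EKPV07} for related uniqueness theorems, and \cite{CXZZ26} for control along nontrivial trajectories.

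Much less is known for measurable regions. Schr\"odinger equations with time-independent coefficients are studied in \cite{BZw19,BZh25}. Niu, Wang and Xiang \cite{NWX25} proved that constant coefficient dispersive equations on $\T$ are observable from every $G$. They deduced the controllability of KdV near constants when $G$ is a product, and exponential decay for linear damped equations. In that work the nonlinearity is a small perturbation. For heat equations, bounded time-dependent potentials have recently been allowed \cite{Zhu26,WZ26}, but the arguments are parabolic.

\subsection{Unique continuation from measurable sets}
To leave the perturbative regime one has to answer the following question. If two large solutions of \eqref{kdv} agree on $G$, are they equal? There are two difficulties.
\begin{enumerate}
\item Carleman estimates propagate vanishing from an open set, and $G$ may have empty interior.
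\item The difference of two solutions satisfies a linear equation whose coefficient depends on $(t,x)$ and is not analytic. The translates of a solution of this equation are no longer solutions, which is what the method of \cite{NWX25} requires.
\end{enumerate}

We also wish to conserve mass in the control problem. Write $G_t=\{x:(t,x)\in G\}$, let $\langle\varphi\rangle_A$ be the average of $\varphi$ over $A$ (zero if $|A|=0$), and let $L^2_M=\{\varphi\in L^2(\T):\langle\varphi\rangle_\T=M\}$. The control acts through the orthogonal projection
\[
\L_Gh=\mathbf 1_G\,\big(h-\langle h(t)\rangle_{G_t}\big).
\]
For product sets this is the operator of \cite{NWX25}, up to a constant factor. Throughout, $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\T)$.

\subsection{Main results}
\begin{theorem}[Unique continuation and observability]\label{thm-uc}
Let $G\subset[0,T]\times\T$ be measurable with $|G|>0$. Let $u,v$ be solutions of \eqref{kdv} with $u(0)\in L^2(\T)$ and $v(0)\in H^2(\T)$.
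\begin{itemize}
\item[(i)] If $u=v$ almost everywhere on $G$, then $u\equiv v$.
\item[(ii)] For every $R>0$ there is $C=C(G,v,R)$ such that, if $u$ and $v$ have the same mean and $\|u(0)\|\le R$, then
\[
\|u(0)-v(0)\|^2\le C\iint_G|u-v|^2\d x\d t .
\]
\end{itemize}
\end{theorem}

In particular, every level set of a nonconstant $L^2$ solution has measure zero. We prove the corresponding statement for the linearized equation as well, and it gives the next result.

\begin{theorem}[Controllability along trajectories]\label{thm-control}
Let $G$ and $v$ be as above, and let $M$ be the mean of $v$. There are $\delta,C>0$ with the following property. If $u_0,u_1\in L^2_M$ and $\varepsilon:=\|u_0-v(0)\|+\|u_1-v(T)\|<\delta$, then there is a control $h$ with $\|h\|_{L^2([0,T]\times\T)}\le C\varepsilon$ such that the solution of
\[
\partial_tu+\partial_x^3u+u\partial_xu=\L_Gh,\qquad u(0)=u_0,
\]
satisfies $u(T)=u_1$.
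\end{theorem}

The main theorem of \cite{NWX25} is the case where $v$ is constant and $G$ is a product.

For stabilization, let $G\subset[0,\infty)\times\T$ satisfy the following assumption. It holds for every time-periodic set of positive measure.
\begin{itemize}
\item[\bf(A)] For some $T>0$, the blocks $G^j=\{(t,x)\in[0,T]\times\T:(t+jT,x)\in G\}$, $j\ge0$, satisfy $\inf_j|G^j|>0$, and $\{\mathbf 1_{G^j}\}$ is precompact in $L^1([0,T]\times\T)$.
\end{itemize}

\begin{theorem}[Global exponential stabilization]\label{thm-stab}
Assume {\bf(A)} and let $M\in\R$. There is $\gamma>0$, and for each $R>0$ a constant $C_R$, such that for all $u_0\in L^2_M$ with $\|u_0-M\|\le R$ the solution of
\begin{equation}\label{damped}
\partial_tu+\partial_x^3u+u\partial_xu=-\L_Gu,\qquad u(0)=u_0,
\end{equation}
is global and satisfies $\|u(t)-M\|\le C_Re^{-\gamma t}\|u_0-M\|$ for $t\ge0$.
\end{theorem}

This is the counterpart, for space-time measurable sets, of the $L^2$ stabilization theorem of \cite{LRZ10}.

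\begin{remark}
We do not know whether Theorem \ref{thm-uc} holds when both solutions are merely in $L^2$. For nonconstant $v$ the proof uses the integrability of KdV. The constants are obtained by compactness and are not explicit.
\end{remark}

\subsection{Strategy of the proof}
After normalization, the difference of two solutions $q,p$ satisfies $f_t+f_{xxx}-3(sf)_x=0$ with $s=q+p$. Let $\N$ be the space of solutions of this linear equation that vanish on $G$.

\subsubsection{Step 1: high frequencies}
High-frequency solutions are close to free Airy waves, and these equidistribute on $G$. Hence $\N$ has finite dimension and its elements lie in $H^2$. This is done in Section \ref{sec-hf}.

\subsubsection{Step 2: a recursion operator}
We look for an operator that acts on $\N$. The Lenard recursion, in its version for two potentials, maps a solution $f=\phi_x$ to a new solution $f^+$. If $f\in\N$, then
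\begin{equation}\label{onG}
f^+=-\phi\,s_x\quad\text{on }G .
\end{equation}
The gradient of $\phi$ vanishes on $G$. If $G$ were open and connected we could normalize $\phi=0$ on $G$. On a Cantor set, however, $\phi$ may behave like a devil's staircase.

\subsubsection{Step 3: the solutions serve as their own probes}
This is the main point. If the functions involved are analytic in $x$, unique continuation is immediate. If they are not, suitable high derivatives or difference quotients of $f^+$ and $s_x$ are asymptotically free waves. By \eqref{onG}, their ratio on $G$ is $-\phi$. Equidistribution forces such a ratio to be constant. So the recursion does act on $\N$. Finite dimensionality then yields an ordinary differential inequality in $x$, and $\N=\{0\}$. Steps 2 and 3 occupy Section \ref{sec-uc}.

\subsection{Relation to classical methods}
Making an operator act on a finite-dimensional space of invisible solutions is the device of Bardos, Lebeau and Rauch \cite{BLR92}. There the operator is $\partial_t$, which is not available here. Our use of small translations of $G$ comes from Miheev's theorem, as in \cite{BD06,NWX25}. The principle that high-frequency control can produce analyticity appears in \cite{HR03,JL13,LL24}. The recursion is classical \cite{GGKM74,CD82}, and Zhang \cite{Zha92} used inverse scattering for unique continuation on the line. What is new, to our knowledge, is Step 3, where the failure of analyticity is itself the source of information.

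\section{High-frequency analysis on measurable sets}\label{sec-hf}

\subsection{Reduction and function spaces}\label{sec-red}
If $u$ has mean $M$, then $q(t,x)=-\frac16(u(t,x+Mt)-M)$ has mean zero and solves
\begin{equation}\label{q}
q_t+q_{xxx}=6qq_x .
\end{equation}
This change of variables translates the slices of $G$, and we keep the name $G$ for its image.

For $0<\tau<1$, let $E$ be the space of restrictions to $[0,\tau]$ of functions $a$ with $\|(1+|\sigma|)^{1/2}\widehat a\|_{L^2}+\|\widehat a\|_{L^1}<\infty$, with the quotient norm. Let $Z$ be the space of real functions
\[
f=\sum_{k\ne0}a_k(t)e^{i(kx+k^3t)},\qquad \|f\|_Z^2=\sum_{k\neq0}\|a_k\|_E^2<\infty .
\]
This is the mean-zero part of the usual Bourgain space, with an equivalent norm. Put $Z^m=\{f\in Z:\partial_x^mf\in Z\}$ and $\delta_hf=f(t,x+h)-f(t,x)$. It is clear from the definition that $\|\delta_hf\|_Z\to0$ as $h\to0$, and that
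\begin{equation}\label{diffq}
\|\delta_hf\|_Z\le|h|\,\|f_x\|_Z,\qquad \lim_{h\to0}|h|^{-1}\|\delta_hf\|_Z=\|f_x\|_Z\in[0,\infty].
\end{equation}
We write $\partial_x^{-1}$ for the mean-zero primitive, and set
\[
S(t)=e^{-t\partial_x^3},\qquad \I F(t)=\int_0^tS(t-t')F(t')\d t',\qquad B(f,g)=\I\partial_x(fg).
\]
We use the following standard estimates \cite{Bou93,CKSTT03,LRZ10}; see also \cite[Appendix B]{NWX25}. One has $Z\subset C_tL^2_x$, and there are $C_0\ge1$ and $\alpha>0$, independent of $\tau$, such that for mean-zero functions
\begin{gather}
\sup_t\|f(t)\|\le C_0\|f\|_Z,\qquad \|S(t)g\|_Z\le C_0\|g\|,\qquad \|\I F\|_Z\le C_0\|F\|_{L^2_{t,x}},\notag\\
\|B(f,g)\|_Z\le C_0\tau^\alpha\|f\|_Z\|g\|_Z. \label{bil}
\end{gather}
Call $s\in Z$ \emph{admissible} if $3C_0\tau^\alpha\|s\|_Z<\frac12$. For such $s$, and for $g\in L^2_0$ and $\rho\in Z$, the equation
\begin{equation}\label{lin}
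V=S(t)g+3B(s,V)+\rho
\end{equation}
has a unique solution in $Z$, and
\begin{equation}\label{linest}
\|V\|_Z\le2C_0\|g\|+2\|\rho\|_Z .
\end{equation}

Given $R\geq1$, we take $\tau$ so small that
\begin{equation}\label{tau}
100\,C_0^2R\,\tau^\alpha\le1,\qquad 4C_0^2\tau^{1/2}\le1 .
\end{equation}
A solution of \eqref{q} with $\|q(0)\|\le R$ then satisfies $q=S(t)q(0)+3B(q,q)$ and $\|q\|_Z\le2C_0R$. It lies in $Z^m$ if $q(0)\in H^m$. The sum of two such solutions is admissible.

The flow of \eqref{q} conserves the $L^2$ norm. On bounded time intervals it is Lipschitz on bounded subsets of $L^2_0$, in both time directions. We may therefore cut $[0,T]$ into short intervals and keep one that meets $G$ in positive measure. Until the end of Section \ref{sec-control} we assume \eqref{tau}, $G\subset[0,\tau]\times\T$ and $|G|>0$, and all solutions of \eqref{q} have mean zero and norm at most $R$.

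\subsection{Equidistribution}
\begin{lemma}\label{lem-equi}
Let $g_n,g_n'\rightharpoonup0$ in $L^2_0$, and put $U_n=S(t)g_n$, $U_n'=S(t)g_n'$. If $b_n\to b$ in $L^2_{t,x}$ and $c\in\R$, then
\[
\iint b_n\,U_n(t,x)\,U_n'(t,x+ct)\d x\d t=\frac{\mathbf 1_{c=0}}{2\pi}\,(g_n,g_n')\iint b\d x\d t+o(1).
\]
Moreover, $\|\L_GU_n\|_{L^2_{t,x}}^2=\frac{|G|}{2\pi}\|g_n\|^2+o(1)$.
\end{lemma}
\begin{proof}
By the Zygmund inequality $\|S(t)g\|_{L^4(\T^2)}\le C\|g\|$ (see \cite{Zyg74} and \cite[Section 2.1]{NWX25}), the products are bounded in $L^2_{t,x}$. By density we may thus assume $b_n=b=\chi(t)e^{-ijx}$. The integral is then
\[
2\pi\sum_k\widehat{g_n}(k+j)\overline{\widehat{g_n'}(k)}\int_0^\tau\chi(t)e^{it((k+j)^3-k^3-ck)}\d t .
\]
If $(j,c)=(0,0)$, this is the stated main term. Otherwise the time integral tends to zero as $|k|\to\infty$, while each term of the sum tends to zero as $n\to\infty$. By Cauchy--Schwarz, so does the sum.

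Finally, $\|U_n\|^2_{L^2(G)}-\|\L_GU_n\|_{L^2_{t,x}}^2=\int|G_t|\langle U_n(t)\rangle_{G_t}^2\d t$. The integrand is at most $\|g_n\|^2$, and it tends to zero for almost every $t$.
\end{proof}

\begin{lemma}\label{lem-free}
Let $s$ be admissible, and let $V_n$ solve \eqref{lin} with data $g_n\rightharpoonup0$ in $L^2_0$ and $\rho_n\to0$ in $Z$. Then $V_n-S(t)g_n\to0$ in $C_tL^2_x$.
\end{lemma}
\begin{proof}
By \eqref{bil} and \eqref{linest}, the solution is a Lipschitz function of $(s,g,\rho)$ on bounded sets. We may therefore assume that $\rho_n=0$, that $s$ is a trigonometric polynomial in $x$ of degree $K$ with smooth coefficients, and that $g_n$ is a trigonometric polynomial with no frequency in $[-4K,4K]$. Put $r=\partial_x^{-1}s$, $U=S(t)g_n$, and
\[
\widetilde V=U+r\,\partial_x^{-1}U+\tfrac12r^2\,\partial_x^{-2}U .
\]
This function is smooth and has mean zero. With $L=\partial_t+\partial_x^3$, a direct computation gives
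\[
L\widetilde V-3(s\widetilde V)_x=(Lr)\,\partial_x^{-1}U+\tfrac12L(r^2)\,\partial_x^{-2}U-\tfrac32\big(sr^2\partial_x^{-2}U\big)_x .
\]
Both this expression and $\widetilde V-U$ are $O(\|g_n\|_{H^{-1}})=o(1)$ in $C_tL^2_x$. By \eqref{linest}, $V_n-\widetilde V\to0$ in $Z$.
\end{proof}

\subsection{High-frequency observability and regularity}
\begin{proposition}\label{prop-hf}
Let $s$ be admissible. There are $C,\eta>0$ such that every solution of \eqref{lin} satisfies
\[
\|V\|_Z\le C\big(\|V\|_{L^2(G')}+\|g\|_{H^{-1}}+\|\rho\|_Z\big)
\]
for all measurable $G'\subset G$ with $|G\setminus G'|\le\eta$. The same holds with $\|\L_GV\|_{L^2_{t,x}}$ in place of $\|V\|_{L^2(G')}$.
\end{proposition}
\begin{proof}
Otherwise there are solutions with $\|V_n\|_Z=1$ and sets with $|G\setminus G_n'|\to0$ for which the three terms on the right tend to zero. Then $g_n$ is bounded in $L^2$ and $g_n\rightharpoonup0$. By Lemmas \ref{lem-equi} and \ref{lem-free}, the square of the observation term equals $\frac{|G|}{2\pi}\|g_n\|^2+o(1)$. Hence $\|g_n\|\to0$, which contradicts \eqref{linest}.
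\end{proof}

Set $G(h)=\{(t,x)\in G:(t,x+h)\in G\}$. Then $|G\setminus G(h)|\to0$ as $h\to0$. We shall often use that the derivative of an $H^1$ function vanishes almost everywhere on each of its level sets.

\begin{lemma}\label{lem-reg}
\begin{itemize}
\item[(i)] Let $V$ solve \eqref{lin}, with $s\in Z^1$ admissible and $\rho\in Z^1$. Let $H\in L^2_tH^1_x$. If $V-H$ is constant on $G_t$ for almost every $t$, then $V\in Z^1$.
\item[(ii)] Let $q$ solve \eqref{q} and let $H\in L^2_tH^2_x$. If $q-H$ is constant on $G_t$ for almost every $t$, then $q\in Z^2$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The function $\delta_hV$ solves \eqref{lin} with datum $\delta_hg$ and remainder $3B(\delta_hs,V(\cdot+h))+\delta_h\rho$. The datum is $O(h)$ in $H^{-1}$ and the remainder is $O(h)$ in $Z$. On $G(h)$ we have $\delta_hV=\delta_hH$, which is $O(h)$ in $L^2$. Proposition \ref{prop-hf} gives $\|\delta_hV\|_Z=O(h)$, and \eqref{diffq} concludes.

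(ii) The function $\delta_hq$ solves \eqref{lin} with $s=2q$ and $\rho=3B(\delta_hq,\delta_hq)$. Since $\|\rho\|_Z=o(\|\delta_hq\|_Z)$, this remainder can be absorbed, and the same argument gives $q\in Z^1$. Now $q_x$ solves \eqref{lin} with $s=2q$ and $\rho=0$, and $q_x=H_x$ on $G$. Apply (i).
\end{proof}

\section{Unique continuation}\label{sec-uc}
Let $q,p\in Z^2$ be solutions of \eqref{q}. Put $s=q+p$ and $w=q-p$, and define
\[
\P f=f_t+f_{xxx}-3(sf)_x,\qquad \Q\phi=\phi_t+\phi_{xxx}-3s\phi_x .
\]
Then $\P\partial_x=\partial_x\Q$, and \eqref{q} gives
\begin{equation}\label{sw}
\P w=0,\qquad \Q s=3ww_x .
\end{equation}
Let $\N=\{f\in Z:\P f=0,\ f=0\text{ on }G\}$. The goal of this section is the following statement.

\begin{proposition}\label{prop-main}
If $w=0$ on $G$, then $w\equiv0$ and $\N=\{0\}$.
\end{proposition}

The case $q=p$ is unique continuation for the linearized equation. We first record that
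\begin{equation}\label{Nprop}
\dim\N<\infty,\qquad \N\subset Z^2 .
\end{equation}
Indeed, Proposition \ref{prop-hf} gives $\|f(0)\|\le C\|f(0)\|_{H^{-1}}$ on $\N$, so the dimension is finite. Lemma \ref{lem-reg}(i) gives $f\in Z^1$. It then applies to $f_x$, with $\rho=3B(s_x,f)\in Z^1$.

\subsection{The recursion}
Every $f\in Z^2$ with $\P f=0$ has a primitive $\phi\in C_tH^3_x$ with $\Q\phi=0$, unique up to a constant. Indeed, $\Q\partial_x^{-1}f$ depends only on $t$, and we subtract its time integral. We fix such a primitive $\zeta$ of $w$. We also introduce the skew-symmetric operator
\[
J=\partial_x^3-2s\partial_x-s_x .
\]

\begin{lemma}\label{lem-rec}
Let $\phi\in C_tH^3_x$ satisfy $\Q\phi=0$ and $\int_\T w\phi\d x=0$ for all $t$. Then there is $\Theta\in C_tH^3_x$ with
\[
\Theta_x=w\phi,\qquad \Q\Theta=3w_x\phi_x .
\]
For any such $\Theta$, the function $f^+=J\phi+w\Theta\in C_tL^2_x$ satisfies $\P f^+=0$.
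\end{lemma}
\begin{proof}
We use the product rule
\[
\P(ab)=a\,\P b+b\,\Q a+3(a_xb_x)_x .
\]
All products below make sense at the stated regularity. The rule gives $\P(\phi w)=3(\phi_xw_x)_x$. Hence $\Q\partial_x^{-1}(w\phi)-3w_x\phi_x$ depends only on $t$, and $\Theta$ is obtained by subtracting its time integral from $\partial_x^{-1}(w\phi)$.

Put $f=\phi_x$ and $e=3ww_x$. From $\P f=0$ and \eqref{sw},
\begin{align*}
\P(f_{xx})&=3s_{xxx}f+9s_{xx}f_x+6s_xf_{xx},\\
\P(sf)&=ef+3s_{xx}f_x+3s_xf_{xx},\\
\P(\phi s_x)&=e_x\phi+3s_{xxx}f+3s_{xx}f_x,\\
\P(\Theta w)&=ef+(e\phi)_x=2ef+e_x\phi .
\end{align*}
Since $f^+=f_{xx}-2sf-\phi s_x+\Theta w$, the terms cancel.
\end{proof}

The choice $\phi=1$, $\Theta=\zeta$ shows that
\begin{equation}\label{fstar}
f_*:=s_x-w\zeta\quad\text{satisfies}\quad \P f_*=0 .
\end{equation}

\subsection{Analyticity or free high frequencies}
The set $G$ plays no role in the next lemma.

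\begin{lemma}\label{lem-alt}
Let $F\in Z$ satisfy $\P F=\kappa\,w\zeta$ for some $\kappa\in\R$, and put $(F_1,F_2,F_3)=(q_x,p_x,F)$. Then one of the following holds.
\begin{itemize}
\item[(a)] Each $F_i(t,\cdot)$ is real-analytic for every $t$.
\item[(b)] There are operators $\Delta_n$ and data $g_{i,n}\rightharpoonup0$ in $L^2_0$ such that
\[
\Delta_nF_i-S(t)g_{i,n}\to0\ \text{ in }C_tL^2_x,\qquad \liminf_n\sum_{i=1}^3\|g_{i,n}\|>0 .
\]
The operators have one of two forms, with $A_n>0$:
\begin{itemize}
\item[(b1)] $\Delta_n=A_n^{-1}\partial_x^{m_n}$, where $m_n\ge1$ and all $F_i$ belong to $\bigcap_mZ^m$;
\item[(b2)] $\Delta_n=A_n^{-1}\delta_{h_n}\partial_x^m$, where all $F_i$ belong to $Z^m$, $h_n\to0$ and $h_n/A_n\to0$.
\end{itemize}
\end{itemize}
\end{lemma}
\begin{proof}
Put $(s_1,s_2,s_3)=(2q,2p,q+p)$ and $(\kappa_1,\kappa_2,\kappa_3)=(0,0,\kappa)$. If all $F_i$ lie in $Z^m$, then $\partial_x^mF_i$ solves \eqref{lin} with potential $s_i$ and remainder
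\begin{equation}\label{rem}
\rho_{i,m}=3\sum_{j=1}^m\binom mjB(\partial_x^js_i,\partial_x^{m-j}F_i)+\kappa_i\,\I\partial_x^m(w\zeta).
\end{equation}
The argument relies on the fact that $s_i$ and $w$ have one more derivative than $(F_1,F_2)$.

Suppose we find operators $\Delta_n$ with the following properties: $\sum_i\|\Delta_nF_i\|_Z=1$; each $\Delta_nF_i$ solves \eqref{lin} with potential $s_i$ and a remainder tending to zero in $Z$; and the data $g_{i,n}=\Delta_nF_i(0)$ tend to zero in $H^{-1}$. Then (b) follows from \eqref{linest} and Lemma \ref{lem-free}.

\emph{Finite regularity.} Suppose there is a largest $m$ such that all $F_i$ lie in $Z^m$. Then $q,p\in Z^{m+1}$, so $\rho_{i,m}\in Z^1$. As in the proof of Lemma \ref{lem-reg}(i), $\delta_h\partial_x^mF_i$ solves \eqref{lin} with a remainder $O(h)$ in $Z$ and a datum $O(h)$ in $H^{-1}$. On the other hand, $A(h)=\sum_i\|\delta_h\partial_x^mF_i\|_Z$ satisfies $A(h)/|h|\to\infty$ by \eqref{diffq}. Any sequence $h_n\to0$ gives (b2), with $A_n=A(h_n)$.

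\emph{Infinite regularity.} Suppose all $F_i$ lie in every $Z^m$. Put
\[
a_m=\sum_i\|\partial_x^mF_i\|_Z,\qquad r_m=\sum_{j=1}^m\binom mja_{j-1}a_{m-j}\quad(m\ge1).
\]
We may assume $a_0>0$. Note that $r_m\ge a_0a_{m-1}$. For $j\ge1$ we have
\[
\|\partial_x^js_i\|_Z+\|\partial_x^{j-1}w\|_{L^\infty_{t,x}}+\|\partial_x^jw\|_{L^2_{t,x}}\le Ca_{j-1}.
\]
Also $\partial_x^m(w\zeta)=\zeta\,\partial_x^mw+\sum_{j=1}^m\binom mj\partial_x^{j-1}w\,\partial_x^{m-j}w$. Hence \eqref{bil} and \eqref{rem} give
\[
\|\rho_{i,m}\|_Z+\|\partial_x^mF_i(0)\|_{H^{-1}}\le Cr_m ,
\]
with $C$ independent of $m$. If $r_{m_n}/a_{m_n}\to0$ along some sequence, we obtain (b1) with $A_n=a_{m_n}$.

Otherwise $a_m\le Kr_m$ for some $K$ and all $m\ge1$. The numbers $b_m=a_m/m!$ then satisfy
\[
b_m\le K\sum_{j=1}^m\frac{b_{j-1}b_{m-j}}j\le K\sum_{i+l=m-1}b_ib_l .
\]
Comparison with the Catalan numbers gives $b_m\le b_0(4Kb_0)^m$, which implies (a).
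\end{proof}

In case (b1) we put $G_n=G$, and in case (b2) we put $G_n=G(h_n)$. In both cases $|G\setminus G_n|\to0$.

\subsection{The primitive is constant on $G$}
\begin{proposition}\label{prop-key}
Assume that $w=0$ on $G$. Let $\phi$, $\Theta$, $f^+$ be as in Lemma \ref{lem-rec}, with $\phi_x\in\N$. Then $\phi$ is almost everywhere equal to a constant on $G$, and $f^+$ has mean zero.
\end{proposition}
\begin{proof}
The mean $\mu$ of $f^+$ does not depend on $t$. Define
\[
F=f^+-\mu-3\mu t\,f_*,\qquad \beta=\phi+3\mu t .
\]
The function $F$ has mean zero. Since $\P1=-3s_x$, \eqref{fstar} gives $\P F=3\mu\,w\zeta$. By Lemma \ref{lem-energy}, $F\in Z$.

Almost everywhere on $G$ we have $w=w_x=0$ and $\phi_x=\phi_{xx}=\phi_{xxx}=0$. Thus $f^+=-\phi s_x$ and $f_*=s_x$ there. With the notation of Lemma \ref{lem-alt},
\begin{equation}\label{rel}
F_1-F_2=0,\qquad F_3+\beta(F_1+F_2)=-\mu\qquad\text{on }G .
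\end{equation}

\emph{Case (a).} For some $t$, the analytic function $w(t)$ vanishes on a set of positive measure. So $w(t)=0$, and $w\equiv0$ by Lemma \ref{lem-energy}. Now $J\phi=F+\mu+3\mu ts_x$ is an ordinary differential equation in $x$ with analytic coefficients and right-hand side. Hence $\phi(t)$ is analytic, and the same reasoning gives $\phi_x\equiv0$. Therefore $\phi$ is constant, and $f^+=-\phi s_x$ has mean zero.

\emph{Case (b).} Since $\beta_x=0$ on $G$, we may differentiate \eqref{rel} in $x$, as often as the regularity of the $F_i$ allows, as if $\beta$ were constant. In case (b2) we then apply $\delta_{h_n}$. Because $\beta$ is Lipschitz in $x$, this produces an error $O(h_n)=o(A_n)$ in $L^2(G_n)$. Writing $U_{i,n}=S(t)g_{i,n}$, we obtain in both cases
\[
\|U_{1,n}-U_{2,n}\|_{L^2(G_n)}+\|U_{3,n}+\beta(U_{1,n}+U_{2,n})\|_{L^2(G_n)}\to0 .
\]
Expand the squares and apply Lemma \ref{lem-equi} with $c=0$ and the weights $\mathbf 1_{G_n}\beta^l$, $l=0,1,2$. With $y_n=g_{1,n}+g_{2,n}$, this gives
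\[
\|g_{1,n}-g_{2,n}\|\to0,\qquad \iint_G\big\|g_{3,n}+\beta(t,x)\,y_n\big\|^2\d x\d t\to0 .
\]
In the last norm, $\beta(t,x)$ is a scalar. If $y_n\to0$ in $L^2$ along a subsequence, then all three $g_{i,n}$ do so, contrary to (b). Thus $\liminf\|y_n\|>0$. Projecting onto $y_n$, we find numbers $c_n$ with $\iint_G|\beta-c_n|^2\to0$. Hence $\beta$ is constant on $G$.

Finally, $\beta\in H^1((0,\tau)\times\T)$, so $\beta_t=0$ almost everywhere on $G$. But $\phi_t=-\phi_{xxx}+3s\phi_x=0$ on $G$. Therefore $\mu=0$ and $\phi=\beta$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-main}}
If $w\not\equiv0$, let $f_0=w\in\N$. If $w\equiv0$, let $f_0$ be any element of $\N$. It suffices to prove that $f_0\equiv0$.

We construct $f_j\in\N$, primitives $\phi_j$ of $f_j$, and functions $\Theta_{j+1}$, such that
\begin{equation}\label{chain}
\Q\phi_j=0,\qquad\phi_j=0\text{ on }G,\qquad \partial_x\Theta_{j+1}=w\phi_j,\qquad f_{j+1}=J\phi_j+w\Theta_{j+1}.
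\end{equation}
Suppose that $f_0,\dots,f_j$ have been constructed. By \eqref{Nprop}, $f_j$ has a primitive $\phi_j\in C_tH_x^3$ with $\Q\phi_j=0$.

We claim that $\int_\T w\phi_j\d x=0$. This is trivial if $w\equiv0$. Otherwise put $\phi_{-1}=0$ and $\Theta_0=1$, so that $\partial_x\phi_l=J\phi_{l-1}+w\Theta_l$ for $0\le l\le j$. Then
\[
\sum_{i+l=j}(\phi_i,\partial_x\phi_l)=\sum_{i+l=j-1}(\phi_i,J\phi_l)+\sum_{\substack{i+l=j+1\\ i,l\ge1}}(\partial_x\Theta_i,\Theta_l)+\int_\T w\phi_j\d x .
\]
The three sums vanish because $\partial_x$ and $J$ are skew-symmetric. This proves the claim.

By Lemma \ref{lem-rec} and Proposition \ref{prop-key}, $\phi_j$ is constant on $G$. We subtract this constant, which does not affect the claim. For the normalized $\phi_j$, let $\Theta_{j+1}$ and $f_{j+1}=f^+$ be given by Lemma \ref{lem-rec}. By Proposition \ref{prop-key}, $f_{j+1}$ has mean zero, so it lies in $Z$ by Lemma \ref{lem-energy}. On $G$ it equals $-\phi_js_x=0$. Thus $f_{j+1}\in\N$, and the construction is complete.

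Since $\dim\N<\infty$, there are $n\ge1$ and constants $c_j$ with $f_n=\sum_{j<n}c_jf_j$. Fix a time $t$ such that $|G_t|>0$ and all $\phi_j(t)$ vanish almost everywhere on $G_t$. At this time consider
\[
Y=(\phi_j,\phi_j',\phi_j'')_{0\le j<n}\in H^1(\T;\R^{3n}).
\]
By \eqref{chain},
\[
\phi_j'''=2s\phi_j'+s'\phi_j+f_{j+1}-w\Theta_{j+1}.
\]
Here $|f_{j+1}|\le C|Y|$ for $j<n$, and $|w|\le|f_0|\le|Y|$. The functions $s$, $s'$ and $\Theta_{j+1}$ are bounded. Hence $|Y'|\le C|Y|$ on $\T$. Since $Y$ vanishes at almost every point of $G_t$, Gronwall's lemma gives $Y\equiv0$. So $f_0(t)=0$, and $f_0\equiv0$ by Lemma \ref{lem-energy}. \qed

\subsection{Proof of Theorem \ref{thm-uc}(i)}
Normalize $u$ and $v$ as in Section \ref{sec-red}, each with its own mean, and call the results $q$ and $p$. Let $c$ be the mean of $u$ minus that of $v$. The hypothesis says that $q(t,x)-p(t,x+ct)$ equals $c/6$ on $G$. By Lemma \ref{lem-reg}(ii), $q\in Z^2$. If $c=0$, Proposition \ref{prop-main} concludes the proof.

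Suppose $c\ne0$, and apply Lemma \ref{lem-alt} with $F=0$ and $\kappa=0$. In case (b) we have $\Delta_nF_1(t,x)=\Delta_nF_2(t,x+ct)$ on $G_n$. By Lemma \ref{lem-equi}, the two sides are asymptotically orthogonal in $L^2(G_n)$, and their squared norms are $\frac{|G|}{2\pi}\|g_{i,n}\|^2+o(1)$. Hence $g_{1,n},g_{2,n}\to0$ in $L^2$. Since also $g_{3,n}\to0$, this contradicts (b). In case (a), $u(t)$ and $v(t)$ are analytic, and for some $t$ they agree on a set of positive measure. Then $u(t)=v(t)$, which contradicts $c\ne0$. \qed

\section{Observability and control along trajectories}\label{sec-control}
In this section $p\in Z^2$ is a solution of \eqref{q}, and $\P,\Q$ are formed with $s=2p$. We take $R$ large enough that $\|p_x(0)\|\le R$. Since $p_x$ solves \eqref{lin} with $\rho=0$, this gives $\|s_x\|_Z\le4C_0R$.

\subsection{Linearized system}
\begin{proposition}\label{prop-linobs}
There is $C>0$ such that
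\begin{itemize}
\item[(a)] $\|f(0)\|\le C\|f\|_{L^2(G)}$ for all $f\in Z$ with $\P f=0$;
\item[(b)] $\|\phi(0)-\langle\phi(0)\rangle_\T\|\le C\|\L_G\phi\|_{L^2_{t,x}}$ for all $\phi\in C_tL^2_x$ with $\Q\phi=0$.
\end{itemize}
\end{proposition}
\begin{proof}
We use Peetre's lemma: if $A$ is bounded and injective, $K$ is compact, and $\|g\|\le C(\|Ag\|+\|Kg\|)$, then $\|g\|\le C'\|Ag\|$. Part (a) then follows from Propositions \ref{prop-hf} and \ref{prop-main}.

For (b), put $\psi=\phi-\langle\phi\rangle_\T$. It solves \eqref{lin} with
\[
\rho=-3\partial_x^{-1}B(s_x,\psi)=-3B(s_x,\partial_x^{-1}\psi)+3\partial_x^{-1}B(s_{xx},\partial_x^{-1}\psi).
\]
By the first expression and \eqref{tau}, this equation can be solved by contraction in $Z$. By the uniqueness in Lemma \ref{lem-energy}, $\psi\in Z$ and $\|\psi\|_Z\le C\|\psi(0)\|$. By the second expression and Proposition \ref{prop-hf},
\[
\|\psi(0)\|\le C\big(\|\L_G\psi\|_{L^2_{t,x}}+\|\partial_x^{-1}\psi\|_Z\big).
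\]
The map $\psi(0)\mapsto\partial_x^{-1}\psi\in Z$ is compact. Indeed, the frequencies $|k|>K$ contribute $O(K^{-1})$, and by the equation each Fourier coefficient of $\psi$ is bounded in $H^1(0,\tau)$, which embeds compactly in $E$.

It remains to check injectivity. If $\L_G\psi=0$, then $\psi$ is constant on almost every slice of $G$. Since $\rho\in Z^1$, Lemma \ref{lem-reg}(i) gives $\psi\in Z^1$. Then $\psi_x\in\N=\{0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-control}]
We take $h=0$ outside the short interval chosen in Section \ref{sec-red}, and transport $u_0$ and $u_1$ to its endpoints by the free flow. It thus suffices to treat
\[
q=S(t)q_0+3B(q,q)+\I\L_Gh\qquad\text{on }[0,\tau].
\]
By \eqref{linest} and the implicit function theorem, $(q_0,h)\mapsto q(\tau)\in L^2_0$ is a $C^1$ map near $(p(0),0)$. Its derivative in $h$ at this point is $h\mapsto f(\tau)$, where $\P f=\L_Gh$ and $f(0)=0$.

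By Lemma \ref{lem-energy}, the adjoint of this derivative is $\phi(\tau)\mapsto\L_G\phi$, where $\Q\phi=0$ and $\phi(\tau)\in L^2_0$. Constants solve $\Q\phi=0$, so $\|\phi(\tau)\|\le C\|\phi(0)-\langle\phi(0)\rangle_\T\|$. By Proposition \ref{prop-linobs}(b), the adjoint is bounded below. The derivative is therefore onto and has a bounded right inverse. A second application of the implicit function theorem gives the control and its estimate.
\end{proof}

\subsection{Nonlinear case}
The next proposition contains Theorem \ref{thm-uc}(ii).

\begin{proposition}\label{prop-nonlin}
Let $\Pi$ be multiplication by $\mathbf 1_G$. If $p=0$, we also allow $\Pi=\L_G$. There is $C>0$ such that all solutions of \eqref{q} with $\|q(0)\|\le R$ satisfy
\[
\|q(0)-p(0)\|\le C\|\Pi(q-p)\|_{L^2_{t,x}} .
\]
\end{proposition}
\begin{proof}
Otherwise there are solutions $q_n$ with $\varepsilon_n=\|q_n(0)-p(0)\|>0$ and $\|\Pi(q_n-p)\|_{L^2_{t,x}}=o(\varepsilon_n)$. We may assume that $q_n(0)\rightharpoonup g$. Put $U_n=S(t)(q_n(0)-g)$.

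By Lemma \ref{lem-smooth}, $q_n-S(t)q_n(0)$ is bounded in $C_tH^{1/2}_x$. Its time derivative is bounded in $C_tH_x^{-3}$, so it is precompact in $C_tL^2_x$. Along a subsequence, $q_n=q+U_n+o(1)$ in $C_tL^2_x$ for some function $q$. Since $U_n\rightharpoonup0$ in $L^2_{t,x}$, Lemma \ref{lem-equi} gives
\[
\|\Pi(q_n-p)\|_{L^2_{t,x}}^2=\|\Pi(q-p)\|_{L^2_{t,x}}^2+\frac{|G|}{2\pi}\|q_n(0)-g\|^2+o(1).
\]
Hence $q_n(0)\to g$ strongly. It follows that $q$ is the solution of \eqref{q} with datum $g$, that $q_n\to q$ in $Z$, and that $\Pi(q-p)=0$.

We claim that $q=p$. For $\Pi=\mathbf 1_G$ this is Theorem \ref{thm-uc}(i). For $\Pi=\L_G$ and $p=0$, Lemma \ref{lem-reg}(ii) gives $q\in Z^2$, and $q_x=0$ on $G$. Proposition \ref{prop-main}, applied to the pair $(q,q)$, then gives $q_x\equiv0$.

The functions $V_n=(q_n-p)/\varepsilon_n$ are bounded in $Z$. They solve \eqref{lin} with $s=2p$ and $\rho_n=3B(q_n-p,V_n)\to0$. So $V_n$ differs by $o(1)$ in $Z$ from a solution of $\P f=0$ whose datum has norm one, while $\Pi V_n\to0$. This contradicts Proposition \ref{prop-linobs}. For $\Pi=\L_G$ we use part (b), noting that $\P=\Q$ when $p=0$.
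\end{proof}

\section{Applications to exponential stabilization}\label{sec-stab}
\begin{proof}[Proof of Theorem \ref{thm-stab}]
In normalized variables, \eqref{damped} reads $q=S(t)q(0)+3B(q,q)-\I\L_Gq$. We have $\|\I\L_Gq\|_Z\le C_0^2\tau^{1/2}\|q\|_Z$. Under \eqref{tau}, the equation is thus solved by contraction in the ball $\|q\|_Z\le2C_0R$. Approximating the datum and the force by smooth functions gives the energy identity
\begin{equation}\label{energy}
\|u(t)-M\|^2+2\int_0^t\|\L_Gu\|^2\d t'=\|u_0-M\|^2 .
\end{equation}
In particular the solution is global.

We claim that there is $C=C(R)$ such that, for every $j$, the solutions of \eqref{damped} with $G^j$ in place of $G$ satisfy
\begin{equation}\label{dampobs}
\|u_0-M\|^2\le C\int_0^T\|\L_{G^j}u\|^2\d t\qquad\text{whenever }\|u_0-M\|\le R .
\end{equation}
Suppose instead that solutions $u_n$, with blocks $G^{j_n}$, violate \eqref{dampobs} with $C=n$. By {\bf(A)}, along a subsequence $\mathbf 1_{G^{j_n}}\to\mathbf 1_{G_\infty}$ in $L^1$, where $|G_\infty|>0$. We may also assume that $\sum_n|G_\infty\setminus G^{j_n}|<|G_\infty|$. Then $G^*=\bigcap_nG^{j_n}$ has positive measure.

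Choose an interval $I=[t_0,t_0+\tau]\subset[0,T]$, with $\tau$ as in \eqref{tau}, on which $G^*$ has positive measure. Let $\widetilde u_n$ solve \eqref{kdv} with $\widetilde u_n(t_0)=u_n(t_0)$. By \eqref{linest},
\[
\|u_n-\widetilde u_n\|_{L^2(I\times\T)}\le C\|\L_{G^{j_n}}u_n\|_{L^2(I\times\T)}.
\]
The quantity $\|\L_GV(t)\|^2=\min_{c\in\R}\int_{G_t}|V-c|^2\d x$ increases with $G$. Proposition \ref{prop-nonlin} for the set $G^*$ therefore gives, with constants independent of $n$,
\[
\|u_n(t_0)-M\|\le C\|\L_{G^*}\widetilde u_n\|_{L^2(I\times\T)}\le C\|\L_{G^{j_n}}\widetilde u_n\|_{L^2(I\times\T)}\le C'\|\L_{G^{j_n}}u_n\|_{L^2(I\times\T)}.
\]
Together with \eqref{energy} at $t=t_0$, this gives \eqref{dampobs} for $u_n$ with a fixed constant, a contradiction.

By \eqref{energy} and \eqref{dampobs}, there is $\lambda_R\in(0,1)$ such that
\[
\|u((j+1)T)-M\|\le\lambda_R\|u(jT)-M\|\qquad\text{for all }j\geq0 .
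\]
After a number of steps depending only on $R$, the norm is at most one, and the factor $\lambda_1$ applies from then on. The theorem follows with $\gamma=T^{-1}\log(1/\lambda_1)$.
\end{proof}

\appendix
\section{Two standard facts}
\begin{lemma}\label{lem-energy}
Let $s\in C([0,\tau];H^2(\T))$ and $F\in L^2_{t,x}$. The equations $\P f=F$ and $\Q\phi=0$, with an $L^2$ datum prescribed at any time, have unique solutions in $C_tL^2_x$. These depend continuously on the data, and $\frac{\rm d}{{\rm d}t}(f,\phi)=(F,\phi)$. If in addition $s\in Z$ is admissible and $f$ has mean zero, then $f\in Z$.
\end{lemma}
\begin{proof}
Since $s_x$ is bounded, the energy estimate
\[
\Big|\frac{\rm d}{{\rm d}t}\|f\|^2\Big|\le3\|s_x\|_{L^\infty}\|f\|^2+2\|F\|\|f\|
\]
holds, and likewise for $\phi$. Friedrichs' commutator lemma justifies this estimate and the duality identity for solutions in $C_tL^2_x$. Existence follows by duality. The last assertion follows from uniqueness, because \eqref{lin} with $\rho=\I F$ has a solution in $Z$.
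\end{proof}

\begin{lemma}[Erdo\u{g}an--Tzirakis \cite{ET13}; see also \cite{BIT11}]\label{lem-smooth}
For every $R,T>0$ and $\sigma<1$ there is $C$ such that the mean-zero solutions of \eqref{q} with $\|q(0)\|\le R$ satisfy
\[
\|q-S(t)q(0)\|_{C([0,T];H^\sigma(\T))}\le C .
\]
\end{lemma}

\end{document}
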